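\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\drho}{\,{\rm d}\rho}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{On almost contractive projections in $C(K)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complemented subspace problem for $C[0,1]$ has a positive answer
for projections of norm close to one. More precisely, there are absolute constants
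$\eps_0>0$ and $C$ with the following property. If $0<\eps\leq\eps_0$, then every
separable $(1+\eps)$-complemented subspace of a real or complex $C(K)$ space is
$(1+C\eps)$-isomorphic to a $C_\sigma$-space, and hence is isomorphic to a space of
continuous functions. The projection itself may be far from every contractive projection.
\end{abstract}

\maketitle

\section{Introduction}

The complemented subspace problem, posed by Pe\l czy\'nski~\cite{Pel60} in 1960, asks
whether the range of a projection on a $C(K)$ space must be isomorphic to a space of the
same kind. For metrizable~$K$, Rosenthal~\cite{Ros72} showed that a range with
non-separable dual is isomorphic to $C[0,1]$, and Benyamini~\cite{Ben78} showed that a
range with separable dual is a quotient of $C(L)$ for some countable compact space~$L$;
see \cite[Section~5]{Ros03} for a full account. If the projection has norm one, its range
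is a $C_\sigma$-space, by results of Lindenstrauss and Wulbert~\cite{LW} and of Friedman
and Russo~\cite{FR}, and separable $C_\sigma$-spaces are isomorphic to $C(K)$ spaces
(see~\cite{Ben73}). Without separability the answer is negative already for norm one, as
Plebanek and Salguero-Alarc\'on~\cite{PS} discovered. The separable problem is listed as
open in the survey~\cite{HT}.

Several extremal properties of operators on $C(K)$ are known to be stable when $K$ is
metrizable. Benyamini~\cite{Ben81} proved that almost isometric embeddings of $C(K)$ into
spaces of continuous functions are close to isometric ones. Avil\'es, Guirao and
Rodr\'{\i}guez~\cite{AGR} proved, for real scalars, that an operator which almost attains
its numerical radius at a given pair is close to one which attains it at a nearby pair.
Their main tool, the continuous \emph{compensation} of measures, also shows that an
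operator of norm at most $1+\eps$ which fixes the constants is within~$\eps$ of a Markov
operator. Our starting point is the question of whether projections enjoy a similar
stability.

For finite-dimensional ranges there is a theorem of Zippin~\cite{Zip}: a real
$n$-dimensional space whose projection constant is close to one is close to
$\ell_\infty^n$, uniformly in~$n$. Kitaev~\cite{Kit} obtained a theorem of the same nature,
with a linear estimate, for almost idempotent unital completely positive maps on matrix
algebras. Related recent work can be found in \cite{KL,Kob}. Finite-dimensional
information alone cannot identify a separable range, since for every $\eps>0$ there are
infinite-dimensional $\mathcal L_{\infty,1+\eps}$-spaces not containing~$c_0$,
see~\cite{BP}. We know of no earlier positive answer to the complemented subspace problem
for $C[0,1]$ under a bound $\|P\|\leq\lambda$ with $\lambda>1$.

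In this paper we give such an answer: \emph{there is $\eps_0>0$ such that the range of
every projection of norm at most $1+\eps_0$ on $C[0,1]$ is isomorphic to a $C(K)$ space}.
The value of $\eps_0$ produced by the proof is very small. We make no claim about
projections of larger norm or about non-separable ranges.

In Section~\ref{sec2} we introduce the \emph{$\delta$-atoms} of a projection
(Definition~\ref{def:atom}), which play the role of point evaluations on its range. We
show that, if there are enough of them, they can be glued into a compact space that
describes the range up to a linear error (Theorem~\ref{th:structure}). Recognizing points
through measures concentrated near them is an old idea in this subject, used for instance
in~\cite{Ben81}; here the compact space is not given in advance.

In Section~\ref{sec3} we prove that almost contractive projections do have enough
$\delta$-atoms (Theorem~\ref{th:atoms}), and we deduce the main results
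(Theorem~\ref{th:main} and Corollary~\ref{cor:main}). An atom is reached by infinitely
many localizations, each of which introduces an error of fixed size. The key point is that
these errors do not add up (Lemma~\ref{lem:key}). Keeping errors bounded by a
self-improving estimate is also the strategy of~\cite{Kit}, where the estimate is
cohomological. Ours is an elementary induction on the distance between two stages.

In Section~\ref{sec4} we turn from the range to the operator. By means of the compensation
theorem of~\cite{AGR}, we show that almost idempotent Markov operators on a metrizable
compact space almost factor through a $C(L)$ space (Theorem~\ref{th:markov}). We then
exhibit almost contractive projections at distance at least $1/2$ from all contractive
ones (Theorem~\ref{th:example}), so the main result cannot be reduced to the case of norm
one by perturbing the projection. Some questions are collected in
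Subsection~\ref{sec:problems}.

\subsection*{Terminology}

Scalars are real or complex unless otherwise stated. We denote by $\T$ the group of
scalars of modulus one, with its Haar probability, and $\sign z=z/|z|$ for $z\neq0$. The
map $z\mapsto z/\max\{|z|,1/2\}$ is $2$-Lipschitz and agrees with $\sign$ on
$\{|z|\geq1/2\}$. The symbol $O(a)$ stands for a quantity whose modulus is at most an
absolute constant times~$a$. The unit ball and unit sphere of a Banach space $X$ are $B_X$
and~$S_X$. Two spaces are \emph{$\lambda$-isomorphic} if some isomorphism $J$ between them
satisfies $\|J\|\|J^{-1}\|\leq\lambda$. A \emph{Markov operator} is a positive operator
$C(K)\to C(L)$ which sends $\one$ to~$\one$.

Compact spaces are Hausdorff. We use that the quotient of a compact metrizable space by a
closed equivalence relation is compact and metrizable. We also use the Borsuk--Dugundji
theorem (see~\cite{Pel68}): if $F$ is a non-empty closed subset of a compact metrizable
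space~$K$, there is a linear extension operator $C(F)\to C(K)$ of norm one.

\begin{defi}
A \emph{$\T$-space} is a compact space $S$ with a continuous action of~$\T$. We write
\[
 H(S):=\{f\in C(S)\colon f(\zeta s)=\zeta f(s)\text{ for all }\zeta\in\T,\ s\in S\}.
\]
A Banach space isometric to some $H(S)$ is called a \emph{$C_\sigma$-space}. We call $S$
\emph{pointed} if it has one fixed point and the action is free on the remaining points.
\end{defi}

The formula $f^\natural(s):=\int_\T\bar\zeta f(\zeta s)\,{\rm d}\zeta$ defines a
contractive projection of $C(S)$ onto~$H(S)$. A set or function is called
\emph{invariant} if it is unchanged by the action.

\section{Ranges of projections with enough atoms}\label{sec2}

In this section and the next, $X\neq\{0\}$ is a separable Banach space and $B$ is the ball
$B_{X^*}$ with the weak$^*$ topology, a metrizable $\T$-space. We regard $X$ as a subspace
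of $H(B)$, writing $x(s)$ for the value of $s\in B$ at $x\in X$. We fix $0<\eps\leq1$ and a
projection
\[
 P\colon H(B)\to X,\qquad \|P\|\leq1+\eps .
\]
Such a projection exists whenever $X$ is the range of a projection $P_0$ on some $C(K)$
with $\|P_0\|\leq1+\eps$: take $Pf:=P_0(f\circ\phi)$, where $\phi(t):=\delta_t|_X$ for
$t\in K$. This passage to the dual ball is due to Benyamini and Lindenstrauss~\cite{BL}.
For $s,t\in B$ and $c>0$ we put
\[
 B(s,c):=\{s'\in B\colon\|s'-s\|\leq c\}
 \quad\text{and}\quad
 D(s,t):=\min_{\zeta\in\T}\|s-\zeta t\|.
\]
Thus $B(s,c)$ is compact and $D$ is a lower semicontinuous pseudometric on~$B$.

\begin{defi}\label{def:atom}
Let $e\in B$ and $\delta>0$.
\begin{enumerate}
\item[(i)] A positive Borel measure $\rho$ on $B$ \emph{represents} $e$ if
$\rho(B)\leq1+\eps$ and
\[
 \int f\drho=(Pf)(e)\quad\text{for every }f\in H(B).
\]
\item[(ii)] We call $e$ a \emph{$\delta$-atom} if it is represented by a measure $\rho$
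with $\rho(B\setminus B(e,\delta))\leq\delta$. Such a measure is a \emph{witness} for~$e$.
\item[(iii)] $P$ has \emph{enough $\delta$-atoms} if for each $x\in S_X$ there is a
$\delta$-atom $e$ with $|x(e)|\geq1/2$.
\end{enumerate}
\end{defi}

\begin{theo}\label{th:structure}
There are absolute constants $\delta>0$ and $C_0$, with $C_0\delta\leq1/2$, such that the
following holds. If $\eps\leq\delta$ and $P$ has enough $\delta$-atoms, then there exist a
pointed metrizable $\T$-space $S$ and a surjective operator $J\colon H(S)\to X$ with
\[
 (1-C_0\eps)\|f\|\leq\|Jf\|\leq(1+\eps)\|f\|\quad\text{for every }f\in H(S).
\]
\end{theo}

Four lemmas precede the proof. We begin with the elementary properties of representing
measures.

\begin{rem}\label{rem:rep}
Every $e\in B$ has a representing measure. Indeed, by the Hahn--Banach theorem the
functional $f\mapsto(Pf)(e)$ is given by a measure $\mu=h|\mu|$ with $\|\mu\|\leq1+\eps$
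and $|h|=1$, and we can take the image of $|\mu|$ under $s\mapsto h(s)s$. If $\rho$
represents~$e$, then $\int x\drho=x(e)$ for all $x\in X$, and the image of $\rho$ under
$s\mapsto\zeta s$ represents~$\zeta e$. If $\rho_n$ represents $e_n$, $e_n\to e$ and
$\rho_n\to\rho$ in the weak$^*$ topology, then $\rho$ represents~$e$, and
$\rho(U)\leq\liminf_n\rho_n(U)$ for every open set~$U$.
\end{rem}

\begin{lem}\label{lem:basic}
Let $\rho$ be a positive measure on $B$ with $\rho(B)\leq1+\eps$, and let $g$ be a Borel
function with $|g|\leq1$ and $\re\int g\drho\geq1-c$. Then
\[
 \rho(B)\geq1-c,\qquad\int(1-|g|)\drho\leq c+\eps,\qquad\int|1-g|^2\drho\leq2(c+\eps).
\]
\end{lem}

\begin{proof}
The first inequality is clear. For the others, note that $\int(1-\re g)\drho\leq c+\eps$,
that $1-|g|\leq1-\re g$ and that $|1-g|^2\leq2(1-\re g)$.
\end{proof}

For the rest of the section $r>0$ is a number smaller than finitely many absolute
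constants, which will be apparent from the proofs. The constants implicit in $O(\cdot)$ do
not depend on~$r$. We set $\delta:=r^4$, assume that $\eps\leq\delta$, and denote by
$\Lambda$ the set of all $\delta$-atoms.

\begin{lem}\label{lem:closed}
The set $\Lambda$ is closed, invariant and contains~$0$.
\end{lem}

\begin{proof}
Invariance follows from Remark~\ref{rem:rep}, and the zero measure is a witness for~$0$.
Let $e_n\in\Lambda$ converge to~$e$, with witnesses $\rho_n$ that we may assume to converge
to some~$\rho$. Then $\rho$ represents~$e$. Take a dense sequence $(y_j)$ in $B_X$ and
consider the open sets
\[
 U_k:=\Big\{s\in B\colon\max_{j\leq k}|y_j(s)-y_j(e)|>\delta+1/k\Big\}.
\]
For fixed $k$ and large $n$ the set $U_k$ misses $B(e_n,\delta)$, so $\rho(U_k)\leq\delta$.
Since the sets $U_k$ increase to $B\setminus B(e,\delta)$, the measure $\rho$ is a witness
for~$e$.
\end{proof}

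\begin{lem}\label{lem:gap}
Let $e,e'\in\Lambda$.
\begin{enumerate}
\item[(i)] If $\|e\|>r^2/2$ and $\rho$ is a witness for $e$, then $\rho(B)=1+O(r^2)$.
\item[(ii)] Either $D(e,e')\leq r^2$ or $D(e,e')\geq1-O(r^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose $x\in B_X$ with $x(e)$ real and greater than $r^2/2$. Then
$x(e)=\int x\drho=\rho(B)x(e)+O(\delta)$, and we divide by $x(e)$.

(ii) Suppose that $D(e,e')>r^2$. By symmetry we may assume that $\|e\|>r^2/2$, and we take
$x$ and $\rho$ as in~(i). The compact invariant sets $\T B(e,\delta)$ and
$\T B(e',\delta)$ are disjoint. Averaging a Urysohn function over~$\T$, we get an invariant
continuous $\chi\colon B\to[0,1]$ equal to $1$ on the first set and to $0$ on the second.
The function
\[
 f:=\frac{\chi x}{\max\{|x|,r^2/4\}}
\]
belongs to the unit ball of $H(B)$, and $f=\sign x=1+O(r^2)$ on $B(e,\delta)$. Hence
$(Pf)(e)=1+O(r^2)$ by~(i), whereas $|(Pf)(e')|\leq\delta$. Since $\|Pf\|\leq1+\eps$, it
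follows that $D(e,e')\geq1-O(r^2)$.
\end{proof}

Taking $e'=0$, we see that each $e\in\Lambda$ satisfies either $\|e\|\leq r^2$ or
$\|e\|\geq1-O(r^2)$. In the second case we call $e$ a \emph{large} atom. Near a large atom
there is a much more concentrated one, and this is the source of the linear estimate.

\begin{lem}\label{lem:sharp}
Let $e\in\Lambda$ be large and $N:=\T B(e,r)$. There exist $\tilde e\in N$ and a measure
$\rho$ representing $\tilde e$ such that
\[
 \rho(B)\geq1-\eps,\qquad\rho(B\setminus N)=O(\eps/r),\qquad
 \int\|s-\tilde e\|^2\drho(s)=O(\eps/r).
\]
\end{lem}

\begin{proof}
\emph{Step 1.} Since $N$ is closed and invariant, its characteristic function is the
pointwise limit of a sequence of invariant continuous functions $\chi_n\colon B\to[0,1]$.
Let $f\in H(B)$. By dominated convergence, the bounded sequence $(P(\chi_nf))$ of $X$
converges pointwise on $B$ to an element $P_Nf$ of~$X^{**}$. It is a Borel function on~$B$,
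and
\begin{equation}\label{eq:PN}
 (P_Nf)(s)=\int_Nf\drho=\int P_Nf\drho
 \quad\text{whenever $\rho$ represents $s$}.
\end{equation}
In particular $P_N$ is linear and $\|P_Nf\|\leq(1+\eps)\sup_N|f|$.

Choose $x\in B_X$ with $x(e)$ real and at least $3/4$, and set $g:=x/\max\{|x|,1/2\}$. Then
$g$ is $2$-Lipschitz for the norm, $g(e)=1$ and $|g|=1$ on~$N$. If $\|s-\zeta e\|\leq r$,
then $|g(s)-\zeta|\leq2r$. Therefore
\begin{equation}\label{eq:near}
 \|s-g(s)e\|\leq3r\quad\text{for every }s\in N.
\end{equation}
Define
\[
 p:=P_Ng,\qquad a(s):=1+\eps-|p(s)|\quad(s\in B).
\]
By~\eqref{eq:PN}, any measure $\rho$ representing $s$ satisfies
$\rho(B\setminus N)\leq a(s)$. Using a witness for $e$ and Lemma~\ref{lem:gap}(i), we get
$a(e)=O(r^2)$.

\emph{Step 2.} Let $y\in B_X$. For all $s\in B$ we have $|y(s)-(P_Ny)(s)|\leq a(s)$, and
\eqref{eq:near} gives $\|P_Ny-y(e)p\|\leq3r(1+\eps)\leq1/2$. Thus, for $s,t\in B$,
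\[
 |y(s)-y(t)|\leq a(s)+a(t)+|p(s)-p(t)|+\tfrac12\|s-t\|.
\]
Taking the supremum over $y$ we obtain
\begin{equation}\label{eq:diam}
 \|s-t\|\leq2\big(a(s)+a(t)+|p(s)-p(t)|\big).
\end{equation}
We can rotate $t$ so that $|p(s)-p(t)|=|a(s)-a(t)|$, whence $D(s,t)\leq4(a(s)+a(t))$. With
$t=e$ this yields
\begin{equation}\label{eq:outside}
 a(s)\geq r/4-O(r^2)\geq r/8\quad\text{for every }s\in B\setminus N.
\end{equation}

\emph{Step 3.} Let $M:=\|p\|$ and $a_0:=\inf_Ba=1+\eps-M$, so that $a_0=O(r^2)$. Pick
$\tilde e\in B$ with $p(\tilde e)$ real and at least $(1-\eps)M$, and let $\rho$ represent
$\tilde e$. As $a(\tilde e)\leq a_0+2\eps<r/8$, we have $\tilde e\in N$. By~\eqref{eq:PN},
Lemma~\ref{lem:basic} applies to $p/M$ and gives
\[
 \rho(B)\geq1-\eps,\qquad\int(a-a_0)\drho=O(\eps),\qquad\int|M-p|^2\drho=O(\eps).
\]
Outside $N$ we have $a-a_0\geq r/16$ by~\eqref{eq:outside}, so
$\rho(B\setminus N)=O(\eps/r)$. Since $a\leq a_0+|M-p|$, inequality~\eqref{eq:diam} with
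$t=\tilde e$ shows that
\begin{equation}\label{eq:square}
 \int\|s-\tilde e\|^2\drho(s)=O(a_0^2+\eps).
\end{equation}
Finally, because $|g|=1$ on~$N$,
\[
 M\geq\re\Big(\overline{g(\tilde e)}\int_Ng\drho\Big)
 =\rho(N)-\frac12\int_N|g-g(\tilde e)|^2\drho\geq1-O(\eps/r)-O(a_0^2).
\]
Hence $a_0=O(\eps/r)+O(a_0^2)$. The last term is at most $a_0/2$, because $a_0=O(r^2)$.
So $a_0=O(\eps/r)$, and \eqref{eq:square} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
\emph{Step 1: the points.} By Lemma~\ref{lem:closed}, the set
\[
 \Omega:=\bigcup_{e\in\Lambda}B(e,r)=B\cap(\Lambda+rB)
\]
is compact and invariant. By Lemma~\ref{lem:gap}(ii), any $s,t\in\Omega$ satisfy either
$D(s,t)\leq3r$ or $D(s,t)\geq1/2$. Consequently
\[
 s\sim t\iff D(s,t)\leq3r
\]
is a closed equivalence relation on~$\Omega$. Let $q\colon\Omega\to L$ be the quotient map,
let $Z$ be the class of~$0$, and put $L_0:=L\setminus\{q(0)\}$. The class of an atom $e$
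contains $\T B(e,r)$. Every class contains an atom, and the atoms outside $Z$ are large.

\emph{Step 2: the signs.} Given $l\in L_0$, there is $x\in B_X$ with $|x|>1/2$ on
$q^{-1}(l)$; it suffices that $|x(e)|>3/4$ for one $e$ in this class. As $q$ is a closed
map, the same $x$ works for all points of a neighborhood of~$l$. So there exist a partition
of unity $(\varphi_i)$ on $L_0$, with locally finite supports, and vectors $x_i\in B_X$ with
$|x_i|>1/2$ on $q^{-1}(\supp\varphi_i)$.

Let $\Gamma:=\{(s,t)\colon s,t\in\Omega\setminus Z,\ s\sim t\}$ and fix $(s,t)\in\Gamma$.
For the finitely many $i$ with $q(s)\in\supp\varphi_i$, put
$\theta_i(s,t):=\sign(x_i(s)/x_i(t))$. Then
\begin{equation}\label{eq:thetai}
 |\theta_i(s,t)-\zeta|\leq2\|s-\zeta t\|\quad\text{for every }\zeta\in\T .
\end{equation}
In particular, all these numbers lie within $6r$ of a common point of~$\T$. We define their
weighted mean by
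\[
 \theta(s,t):=\zeta\exp\Big(\sum_i\varphi_i(q(s))\Log\big(\bar\zeta\,\theta_i(s,t)\big)\Big),
\]
where $\Log$ is the principal logarithm and $\zeta\in\T$ is any point at distance less than
$1/2$ from all of them. (For real scalars they coincide, and $\theta(s,t)$ is their common
value.) The result does not depend on~$\zeta$, because $\Log(zw)=\Log z+\Log w$ when $z$ and
$w$ have positive real part. Locally one can keep $\zeta$ fixed, so
$\theta\colon\Gamma\to\T$ is continuous. It inherits from the functions $\theta_i$ the
identities
\[
 \theta(s,t)\theta(t,t')=\theta(s,t'),\qquad\theta(\zeta s,t)=\zeta\,\theta(s,t).
\]
Moreover,
\begin{equation}\label{eq:theta}
 |\theta(s,t)-\zeta|\leq8\|s-\zeta t\|\quad\text{for every }\zeta\in\T .
\end{equation}
This follows from~\eqref{eq:thetai} if $\|s-\zeta t\|<1/4$, and is trivial otherwise.

Declare that $s\approx t$ if either $s,t\in Z$, or else $(s,t)\in\Gamma$ and
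$\theta(s,t)=1$. This is a closed equivalence relation on~$\Omega$, compatible with the
action of~$\T$. Its classes have norm diameter $O(r)$, by~\eqref{eq:theta} applied to a
$\zeta$ with $\|s-\zeta t\|\leq3r$. The quotient $S:=\Omega/{\approx}$ is a pointed
metrizable $\T$-space, and we identify $H(S)$ with
\[
 Y:=\{f\in C(\Omega)\colon f|_Z=0\text{ and }f(s)=\theta(s,t)f(t)
 \text{ for all }(s,t)\in\Gamma\}.
\]
If $f\in Y$, then $|f|$ is constant on each $\sim$-class and, by~\eqref{eq:theta},
\begin{equation}\label{eq:lip}
 |f(s)-f(t)|\leq8\|f\|\,\|s-t\|\quad\text{whenever }s\sim t.
\end{equation}

\emph{Step 3: the operator.} A Borsuk--Dugundji extension operator followed by
$f\mapsto f^\natural$ gives a contractive linear extension operator $E\colon Y\to H(B)$.
Set $J:=PE$, so that $\|J\|\leq1+\eps$. We claim that
\begin{equation}\label{eq:Jf}
 |(Jf)(e)-f(e)|=O(r^2)\|f\|\quad\text{for all }f\in Y,\ e\in\Lambda .
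\end{equation}
Indeed, let $\rho$ be a witness for~$e$. As $B(e,\delta)$ is contained in the class of~$e$,
\eqref{eq:lip} gives
\[
 (Jf)(e)=\int Ef\drho=\rho(B)f(e)+O(\delta)\|f\|.
\]
If $e\in Z$, then $f(e)=0$. Otherwise $\rho(B)=1+O(r^2)$ by Lemma~\ref{lem:gap}(i). This
proves~\eqref{eq:Jf}.

\emph{Step 4: surjectivity.} Let $x\in B_X$. Its oscillation on each $\approx$-class is
$O(r)$. Hence every point of $S$ has a neighborhood over which $x$ is within $O(r)$ of a
constant. A finite partition of unity provides $h\in C(S)$, regarded as a function
on~$\Omega$, such that $|x-h|=O(r)$ on~$\Omega$. Then $f:=h^\natural\in Y$ also satisfies
$|x-f|=O(r)$ on~$\Omega$, and so $\|f\|\leq2$. Since $P$ has enough $\delta$-atoms,
\eqref{eq:Jf} implies that
\[
 \|x-Jf\|\leq2\sup_\Lambda|x-Jf|=O(r)\leq1/2 .
\]
Thus $B_X\subseteq J(2B_Y)+\frac12B_X$, and iteration shows that $J$ is onto.

\emph{Step 5: the lower estimate.} Let $f\in S_Y$. Then $|f|=1$ on the $\sim$-class of some
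large atom~$e$. This class contains $N=\T B(e,r)$. Take $\tilde e$ and $\rho$ from
Lemma~\ref{lem:sharp}. For $s\in N$, \eqref{eq:lip} gives
\[
 \re\big(\overline{f(\tilde e)}f(s)\big)=1-\tfrac12|f(s)-f(\tilde e)|^2
 \geq1-32\|s-\tilde e\|^2 .
\]
Therefore
\[
 \|Jf\|\geq\Big|\int Ef\drho\Big|
 \geq\rho(N)-32\int\|s-\tilde e\|^2\drho(s)-\rho(B\setminus N)\geq1-O(\eps/r).
\]
Fixing $r$ small enough, we obtain the theorem with $\delta=r^4$ and $C_0=O(1/r)$.
\end{proof}

\section{Existence of atoms for almost contractive projections}\label{sec3}

We now show that the hypothesis on atoms in Theorem~\ref{th:structure} holds automatically
when $\eps$ is small.

\begin{theo}\label{th:atoms}
For every $\delta>0$ there is $\eps(\delta)>0$, independent of $X$ and~$P$, with the
following property. If $\eps\leq\eps(\delta)$, then for each $x_0\in S_X$ there is a
$\delta$-atom $e$ with $|x_0(e)-1|\leq\delta$.
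\end{theo}

Before proving this, we draw the main consequences.

\begin{theo}\label{th:main}
There are absolute constants $\eps_0>0$ and $C$ with the following property. Let $K$ be a
compact space and let $X\neq\{0\}$ be a separable subspace of $C(K)$ which is the range of
a projection of norm at most $1+\eps$, where $0<\eps\leq\eps_0$. Then $X$ is
$(1+C\eps)$-isomorphic to the $C_\sigma$-space $H(S)$ for some pointed metrizable
$\T$-space~$S$.
\end{theo}

\begin{proof}
Pass to a projection $P\colon H(B)\to X$ as at the beginning of Section~\ref{sec2}. Take
$\delta\leq1/2$ and $C_0$ from Theorem~\ref{th:structure} and put
$\eps_0:=\min\{\delta,\eps(\delta)\}$. By Theorem~\ref{th:atoms}, $P$ has enough
$\delta$-atoms. Theorem~\ref{th:structure} gives the conclusion with $C:=2(1+C_0)$.
\end{proof}

\begin{cor}\label{cor:main}
Under the assumptions of Theorem~\ref{th:main}, $X$ is isomorphic to $C(L)$ for some
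compact metric space~$L$. More precisely, either $X$ is isomorphic to $C[0,1]$, or $X$ is
$(1+C\eps)$-isomorphic to $C_0(L_0)$ for a countable locally compact space~$L_0$.
\end{cor}

\begin{proof}
We include the standard argument, which works for both fields. Let $L_0$ be the space of
free orbits of~$S$. It is locally compact, separable and metrizable, and its one-point
compactification is $S/\T$. On each free orbit some $h\in H(S)$ does not vanish. If $h$ has
no zeros on a compact invariant set $F\subseteq S$, then multiplication by $\sign h$ is an
isometry of $C(F/\T)$ onto $H(F)$.

If $L_0$ is countable, it is a disjoint union of compact open sets of the form $F/\T$, with
$F$ as above. Hence $H(S)$ is isometric to $C_0(L_0)$. This space is $\ell_\infty^n$ if
$L_0$ is finite. Otherwise it is a hyperplane of $C(S/\T)$, and is isomorphic to $C(S/\T)$
because the latter contains a complemented copy of~$c_0$.

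If $L_0$ is uncountable, we can choose $F$ so that $F/\T$ is uncountable. The
Borsuk--Dugundji theorem and averaging show that $H(S)$ contains a complemented copy of
$H(F)$, that is, of $C(F/\T)$. In turn, $H(S)$ is complemented in $C(S)$. By Milutin's
theorem (see~\cite{Pel68}), the space of continuous functions on any uncountable compact
metric space is isomorphic to $C[0,1]$. Since $C[0,1]$ is isomorphic to its own $c_0$-sum,
Pe\l czy\'nski's decomposition method~\cite{Pel60} shows that $H(S)$ is isomorphic to
$C[0,1]$.
\end{proof}

\begin{rem}
The term $C\eps$ in Theorem~\ref{th:main} cannot be replaced by $o(\eps)$. Indeed, the only
two-dimensional $C_\sigma$-space is $\ell_\infty^2$, and the distance from a plane $X$ to
$\ell_\infty^2$ is at least the projection constant of~$X$. There are planes whose
projection constant is greater than, and arbitrarily close to, one.
\end{rem}

The proof of Theorem~\ref{th:atoms} occupies the three subsections below. We first find
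representing measures on which three given elements of $X$ are nearly constant.

\begin{lem}\label{lem:three}
Let $x\in S_X$ and $y,z\in B_X$. There is $e\in B$ with $\re x(e)\geq1-2\sqrt\eps$ such
that every measure $\rho$ representing $e$ satisfies $\rho(B)=1+O(\sqrt\eps)$ and
\[
 \int\big(|x-x(e)|+|y-y(e)|+|z-z(e)|\big)\drho=O(\eps^{1/4}).
\]
\end{lem}

\begin{proof}
Let $e$ maximize the continuous function $G:=\re x+\sqrt\eps\,(|y|^2+|z|^2)$ on~$B$. Then
$1\leq G(e)\leq3$, so $\re x(e)\geq1-2\sqrt\eps$ and $|1-x(e)|^2\leq4\sqrt\eps$. By
Lemma~\ref{lem:basic}, $\rho(B)\geq1-2\sqrt\eps$ and $\int|1-x|^2\drho=O(\sqrt\eps)$.
Since $\int G\drho\leq(1+\eps)G(e)\leq G(e)+3\eps$ and $\int x\drho=x(e)$, we have
\[
 \int(|y|^2+|z|^2)\drho\leq|y(e)|^2+|z(e)|^2+3\sqrt\eps .
\]
Expanding the square shows that $\int|y-y(e)|^2\drho\leq\int|y|^2\drho-|y(e)|^2+\eps$, and
similarly for~$z$. We add these two inequalities and apply the Cauchy--Schwarz inequality.
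\end{proof}

The error in this argument grows with the number of vectors, whereas an atom must deal with
all of $B_X$ at once. For this reason we shall treat the vectors one at a time.

\subsection{Construction}\label{sub:construction}

Fix $0<\eta\leq1/300$ and assume that $\eps\leq\eta^{16}$. Fix $x_0\in S_X$ and a dense
sequence $(y_k)_{k\geq0}$ in~$B_X$, and let
\[
 u:=\frac{x_0}{\max\{|x_0|,1/2\}}\in H(B).
\]
Given scalars $c_0,c_1,\dots$ of modulus at most one, we define recursively
\begin{align*}
 w_k&:=\max\big\{1-|u|,\ |x_k-u|,\ |y_k-c_ku|\big\},&
 A_k&:=\{s\in B\colon w_k(s)\leq\eta\},\\
 \chi_k&:=\min\big\{1,\max\{0,2-2w_k/\eta\}\big\},&
 x_{k+1}&:=P(\chi_ku).
\end{align*}
The functions $w_k$ and $\chi_k$ are continuous and invariant. We have $\chi_k=0$ outside
$A_k$ and $\chi_k=1$ where $w_k\leq\eta/2$. The vector $x_k\in X$ has norm at most $1+\eps$
and depends only on $c_0,\dots,c_{k-1}$. The scalars will be chosen in
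Subsection~\ref{sub:atom}.

If $\rho$ represents $s\in B$, then $x_{k+1}(s)=\int\chi_ku\drho$, and therefore
\begin{equation}\label{eq:mass}
 \rho(B\setminus A_k)\leq\int(1-\chi_k)\drho\leq1+\eps-|x_{k+1}(s)|.
\end{equation}

\subsection{Properties}

The definition of $A_k$ involves only $u$, $x_k$ and~$y_k$, and the sets $A_k$ need not
decrease. Nevertheless, all the earlier conditions remain valid on $A_k$ up to a constant
factor, whatever the scalars may be.

\begin{lem}\label{lem:key}
If $0\leq j\leq k$ and $s\in A_k$, then
\[
 |x_j(s)-u(s)|\leq16\eta\quad\text{and}\quad|y_j(s)-c_ju(s)|\leq42\eta .
\]
\end{lem}

\begin{proof}
Both inequalities are clear for $j=k$. Let $d(j,k):=\sup_{A_k}|x_j-u|$, with
$\sup\emptyset=0$. Fix $j<k$, a point $s\in A_k$ and a measure $\rho$ representing~$s$.
Since $|u(s)|\geq1-\eta$ and $\eps\leq\eta$, inequality~\eqref{eq:mass} gives
\begin{equation}\label{eq:two}
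 \rho(B\setminus A_{k-1})\leq\int(1-\chi_{k-1})\drho\leq3\eta,
 \qquad
 \rho(B\setminus A_j)\leq2\eta+d(j+1,k).
\end{equation}
Also, $\int\chi_{k-1}u\drho=x_k(s)$ is within $\eta$ of $u(s)$, so
\begin{equation}\label{eq:u}
 \Big|\int u\drho-u(s)\Big|\leq4\eta .
\end{equation}
As $x_j(s)=\int x_j\drho$, it follows that $|x_j(s)-u(s)|\leq4\eta+\int|x_j-u|\drho$. The
integrand is at most $\eta$ on $A_j$, at most $d(j,k-1)$ on $A_{k-1}\setminus A_j$, and at
most $3$ on $B\setminus A_{k-1}$. These three sets cover~$B$, so \eqref{eq:two} and
$\rho(B)\leq2$ yield
\[
 d(j,k)\leq15\eta+d(j,k-1)\big(2\eta+d(j+1,k)\big).
\]
In both terms on the right the two indices are closer together than $j$ and~$k$. Since
$15\eta+16\eta\cdot18\eta\leq16\eta$, induction on $k-j$ proves that $d(j,k)\leq16\eta$.

Now \eqref{eq:two} gives $\rho(B\setminus A_j)\leq18\eta$. Using \eqref{eq:u} once more,
\[
 |y_j(s)-c_ju(s)|\leq4\eta+\int|y_j-c_ju|\drho\leq4\eta+2\eta+2\cdot18\eta=42\eta .
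 \qedhere
\]
\end{proof}

\subsection{The atom}\label{sub:atom}

It remains to choose the scalars so that each $A_k$ carries most of a representing measure.

\begin{lem}\label{lem:choice}
Suppose that $\eta$ is smaller than a suitable absolute constant. Then the scalars $c_k$
can be chosen so that, for every $k\geq0$, the set
\[
 A_k':=\{s\in A_k\colon|u(s)-1|\leq\eta\}
\]
contains a point $e_k$ represented by a measure $\rho_k$ with
$\rho_k(B\setminus A'_k)\leq\eta$.
\end{lem}

\begin{proof}
We argue by induction, keeping the additional condition $\|x_k\|\geq1-\eta^2$, which holds
for $k=0$. Suppose that $c_0,\dots,c_{k-1}$ have been chosen and that the condition holds
for~$k$. Apply Lemma~\ref{lem:three} to $x_k/\|x_k\|$, $y_k$ and~$x_0$. We get a point $e$,
represented by a measure~$\rho$, such that $|x_k(e)|\geq1-O(\eta^2)$,
$\rho(B)=1+O(\eta^4)$ and
\begin{equation}\label{eq:conc}
 \int\big(|x_k-x_k(e)|+|y_k-y_k(e)|+|u-u(e)|\big)\drho=O(\eta^4).
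\end{equation}
Here we used that $|u-u(e)|\leq2|x_0-x_0(e)|$. In particular $\int u\drho=u(e)+O(\eta^4)$.

{\sc Claim.} $|x_k(e)-u(e)|=O(\eta^2)$ and $|u(e)|=1$.

For $k=0$ this follows from the definition of~$u$. Let $k\geq1$. By~\eqref{eq:mass},
\[
 \rho(B\setminus A_{k-1})\leq\int(1-\chi_{k-1})\drho=O(\eta^2).
\]
Hence $x_k(e)=\int\chi_{k-1}u\drho=u(e)+O(\eta^2)$, and so $|u(e)|\geq1-O(\eta^2)$. By
Lemma~\ref{lem:key}, $|x_0-u|\leq16\eta$ on $A_{k-1}$. Integrating, we find that
$x_0(e)=u(e)+O(\eta)$. Thus $|x_0(e)|\geq1/2$, which means that $|u(e)|=1$. This proves the
claim.

Set $c_k:=y_k(e)/u(e)$. By the claim, $|c_k|\leq1$ and $w_k(e)=O(\eta^2)\leq\eta/4$.
From~\eqref{eq:conc} we have $\int|w_k-w_k(e)|\drho=O(\eta^4)$. Markov's inequality now
gives
\begin{equation}\label{eq:bad}
 \rho\big(\{w_k>\eta/2\}\cup\{|u-u(e)|>\eta\}\big)=O(\eta^3)\leq\eta .
\end{equation}
Consequently
\[
 \|x_{k+1}\|\geq\Big|\int\chi_ku\drho\Big|\geq|u(e)|-O(\eta^3)\geq1-\eta^2 .
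\]
The implicit constants do not depend on~$k$, so the induction can continue. Finally, rotate
$e$ and $\rho$ by $\overline{u(e)}$ to obtain $e_k$ and~$\rho_k$. They have the required
properties by~\eqref{eq:bad} and the invariance of~$w_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:atoms}]
Take $\eta\leq\delta/86$ small enough for Lemma~\ref{lem:choice}, and let
$\eps(\delta):=\eta^{16}$. Choose $c_k$, $e_k$ and $\rho_k$ as in that lemma. Along a
subsequence, $e_k\to e$ and $\rho_k\to\rho$, and then $\rho$ represents~$e$. By
Lemma~\ref{lem:key}, the closed set
\[
 F_n:=\{s\in B\colon|x_0(s)-1|\leq17\eta\text{ and }|y_j(s)-c_j|\leq43\eta
 \text{ for all }j\leq n\}
\]
contains $A'_k$ for every $k\geq n$. Therefore $e\in F_n$ and
$\rho(B\setminus F_n)\leq\eta$. The sets $F_n$ decrease, so their intersection $F$ contains
$e$ and satisfies $\rho(B\setminus F)\leq\eta$. By the density of $(y_j)$, the norm
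diameter of $F$ is at most $86\eta\leq\delta$. Thus $e$ is a $\delta$-atom, and
$|x_0(e)-1|\leq17\eta\leq\delta$.
\end{proof}

\section{Beyond the range}\label{sec4}

We now ask what can be said about the operator itself. It admits an approximate
factorization with the expected properties (Subsection~\ref{sub:markov}), but it need not
be close to a contractive projection (Subsection~\ref{sub:example}).

\subsection{Almost idempotent Markov operators}\label{sub:markov}

In this subsection the scalars are real. The next result is an analogue, for Markov
operators on compact metric spaces, of Kitaev's finite-dimensional factorization
theorem~\cite{Kit}.

\begin{theo}\label{th:markov}
There is an absolute constant $C_1$ with the following property. Let $K$ be a compact
metric space, $\eps>0$, and $T$ a Markov operator on $C(K)$ with $\|T^2-T\|\leq\eps$. Then
there exist a compact metric space $L$ and Markov operators $U\colon C(K)\to C(L)$ and
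$V\colon C(L)\to C(K)$ such that
\[
 \|UV-I\|\leq C_1\eps\quad\text{and}\quad\|VU-T\|\leq C_1\eps .
\]
\end{theo}

We need a version of Theorem~\ref{th:main} which respects the constants.

\begin{lem}\label{lem:unital}
In the situation of Theorem~\ref{th:main}, suppose that $\one\in X$ and that $\eps$ is
smaller than a suitable absolute constant. Then there exist a compact metric space $L$ and
an isomorphism $V_0\colon C(L)\to X$ such that $V_0\one=\one$ and both $\|V_0\|$ and
$\|V_0^{-1}\|$ are $1+O(\eps)$.
\end{lem}

\begin{proof}
Take an isomorphism $J\colon H(S)\to X$ with $\|J\|,\|J^{-1}\|\leq1+O(\eps)$ and let
$h:=J^{-1}\one$. If $f\in H(S)$ has norm one, then $\max_\pm\|\one\pm Jf\|=1+\|Jf\|$, so
$\max_\pm\|h\pm f\|\geq2-O(\eps)$. If $s\in S$ is not the fixed point, we can choose such
an $f$ vanishing outside the invariant open set $\{|h|<|h(s)|+\eps\}$. Then
\[
 2-O(\eps)\leq\max\{\|h\|,\ 1+|h(s)|+\eps\}.
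\]
Since $\|h\|\leq1+O(\eps)$, we conclude that $|h(s)|=1+O(\eps)$. Thus $S$ is the disjoint
union of three compact sets: $L:=\{h\geq1/2\}$, its image under the action of~$-1$, and the
fixed point. Restriction to $L$ identifies $H(S)$ isometrically with $C(L)$, and with this
identification we define $V_0g:=J(g\cdot h|_L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:markov}]
We may assume that $\eps$ is small, since otherwise a one-point space $L$ will do, provided
that $C_1$ is large. Let $R:=2T-I$, so that $R^2=I+4(T^2-T)$. The binomial series defines
$W:=(R^2)^{-1/2}$, which commutes with $R$ and satisfies $W\one=\one$ and
$\|W-I\|=O(\eps)$. Then $P_0:=(I+RW)/2$ is a projection with $P_0\one=\one$ and
$\|P_0-T\|=O(\eps)$. Apply Lemma~\ref{lem:unital} to its range and set
$U_0:=V_0^{-1}P_0$. The operators $U_0$ and $V_0$ send $\one$ to $\one$, have norm
$1+O(\eps)$, and satisfy $U_0V_0=I$ and $V_0U_0=P_0$.

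To make them positive we use the compensation theorem of Avil\'es, Guirao and
Rodr\'{\i}guez \cite[Theorem~3.2]{AGR}. It provides a weak$^*$ continuous map $\xi$ of the
space of signed measures on a compact metric space $K$ into itself such that
$0\leq\xi(\mu)\leq\mu^+$ and $\xi(\mu)(K)=\mu(K)$ whenever $\mu(K)>0$. If $\mu(K)=1$, then
$\xi(\mu)$ is a probability and $\|\mu-\xi(\mu)\|=2\|\mu^-\|=\|\mu\|-1$. Hence
\[
 (Uf)(l):=\int f\,{\rm d}\xi(U_0^*\delta_l)
\]
defines a Markov operator with $\|U-U_0\|\leq\|U_0\|-1=O(\eps)$. The same theorem, applied
to~$L$, gives a Markov operator $V$ with $\|V-V_0\|=O(\eps)$. Both estimates follow.
\end{proof}

\subsection{Projections far from the contractive ones}\label{sub:example}

The scalars are again real or complex.

\begin{theo}\label{th:example}
For every integer $m\geq2$ there exist a countable compact space $K$ and a projection $P$
on $C(K)$, with $P\one=\one$ and $\|P\|\leq1+2/m$, such that $\|P-Q\|\geq1/2$ for every
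projection $Q$ on $C(K)$ with $\|Q\|\leq1$.
\end{theo}

\begin{proof}
Let $F:=\{1,\dots,m\}$. For $j\in F$ and $n\in\N$, let
$F_{j,n}:=\{(i,j,n)\colon i\in F,\ i\neq j\}$. Let $K$ be the union of $F$ and all the sets
$F_{j,n}$, topologized as a finite union of convergent sequences: the triples are isolated
and $(i,j,n)\to i$ as $n\to\infty$. For $f\in C(K)$ write $a(f):=\frac1m\sum_{i\in F}f(i)$
and define
\[
 (Pf)(t):=
 \begin{cases}
 a(f)&\text{if }t\in F,\\[2pt]
 \dfrac1{m-1}\Big(\sum_{s\in F_{j,n}}f(s)+f(j)-a(f)\Big)&\text{if }t\in F_{j,n}.
 \end{cases}
\]
The second expression tends to $a(f)$ as $n\to\infty$, so $Pf\in C(K)$. The operator $P$ is
a projection onto the functions which are constant on $F$ and on each~$F_{j,n}$. Since
$|f(j)-a(f)|\leq\frac{2(m-1)}m\|f\|$, we have $\|P\|\leq1+2/m$.

Suppose that $Q$ is a projection with $\|Q\|\leq1$ and $\|P-Q\|<1/2$. Fix $j$ and~$n$. As
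$P$ fixes $\one_{F_{j,n}}$, the function $h:=Q\one_{F_{j,n}}$ has modulus greater than
$1/2$ on $F_{j,n}$ and less than $1/2$ elsewhere. Let $t_{j,n}\in F_{j,n}$ be a point where
$|h|$ is maximal. The measure $Q^*\delta_{t_{j,n}}$ has norm at most one, and the integral
of $h$ against it is $h(t_{j,n})$. It must therefore be concentrated on~$F_{j,n}$.

Let $t_j$ be a cluster point of $(t_{j,n})_n$. By weak$^*$ continuity, $Q^*\delta_{t_j}$ is
concentrated on $F\setminus\{j\}$. Its total mass $(Q\one)(t_j)$ is not zero. After
normalizing, we get a measure $\nu_j$ on $F\setminus\{j\}$ with $\nu_j(F)=1$ and
$Q^*\nu_j=\nu_j$.

Now $P^*$ annihilates every measure on $F$ of total mass zero. Hence
\[
 \|\nu_j-\nu_1\|=\|(Q-P)^*(\nu_j-\nu_1)\|\leq\tfrac12\|\nu_j-\nu_1\|,
\]
and so $\nu_j=\nu_1$ for every~$j$. But then $\nu_1$ vanishes at each point of~$F$, which
contradicts $\nu_1(F)=1$.
\end{proof}

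\begin{rem}
In the real case, compensation provides a Markov operator $T$ within $2/m$ of this
projection. It satisfies $\|T^2-T\|=O(1/m)$, and its distance to any Markov projection is
at least $1/2-2/m$. Thus one cannot ask for $UV=I$ in Theorem~\ref{th:markov}.
\end{rem}

\subsection{Open questions}\label{sec:problems}

\begin{enumerate}
\item[(a)] How large can the norm of the projection be in the first assertion of
Corollary~\ref{cor:main}? Is every value below $2$ allowed?
\item[(b)] Is a non-separable $(1+\eps)$-complemented subspace of a $C(K)$ space
isomorphic to a $C_\sigma$-space when $\eps$ is small? By~\cite{PS} it need not be
isomorphic to a $C(L)$ space.
\item[(c)] Is every $(1+\eps)$-complemented subspace of a separable $L_1$-predual
isomorphic to an $L_1$-predual when $\eps$ is small?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AGR} A.~Avil\'es, A.~J. Guirao and J.~Rodr\'{\i}guez, \emph{On the
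Bishop-Phelps-Bollob\'as property for numerical radius in $C(K)$ spaces}, J. Math. Anal.
Appl. \textbf{419} (2014), 395--421; arXiv:1212.6761.

\bibitem{Ben73} Y.~Benyamini, \emph{Separable $G$ spaces are isomorphic to $C(K)$ spaces},
Israel J. Math. \textbf{14} (1973), 287--293.

\bibitem{Ben78} Y.~Benyamini, \emph{An extension theorem for separable Banach spaces},
Israel J. Math. \textbf{29} (1978), 24--30.

\bibitem{Ben81} Y.~Benyamini, \emph{Small into-isomorphisms between spaces of continuous
functions}, Proc. Amer. Math. Soc. \textbf{83} (1981), 479--485.

\bibitem{BL} Y.~Benyamini and J.~Lindenstrauss, \emph{A predual of $l_1$ which is not
isomorphic to a $C(K)$ space}, Israel J. Math. \textbf{13} (1972), 246--254.

\bibitem{BP} J.~Bourgain and G.~Pisier, \emph{A construction of $\mathcal L_\infty$-spaces
and related Banach spaces}, Bol. Soc. Brasil. Mat. \textbf{14} (1983), 109--123.

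\bibitem{FR} Y.~Friedman and B.~Russo, \emph{Contractive projections on $C_0(K)$}, Trans.
Amer. Math. Soc. \textbf{273} (1982), 57--73.

\bibitem{HT} D.~de Hevia and P.~Tradacete, \emph{Complemented subspaces of Banach
lattices}, arXiv:2505.24084.

\bibitem{KL} T.~Kania and G.~Lewicki, \emph{Complex $(1^+)$-injective Banach spaces are
$1$-injective}, arXiv:2610.14121.

\bibitem{Kit} A.~Kitaev, \emph{Almost-idempotent quantum channels and approximate
$C^*$-algebras}, arXiv:2405.02434.

\bibitem{Kob} T.~Kobos, \emph{A simple proof of the characterization of $\ell_\infty^n$ by
norm-one projections and a stability estimate}, arXiv:2611.19902.

\bibitem{LW} J.~Lindenstrauss and D.~E. Wulbert, \emph{On the classification of the Banach
spaces whose duals are $L_1$ spaces}, J. Funct. Anal. \textbf{4} (1969), 332--349.

\bibitem{Pel60} A.~Pe\l czy\'nski, \emph{Projections in certain Banach spaces}, Studia
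Math. \textbf{19} (1960), 209--228.

\bibitem{Pel68} A.~Pe\l czy\'nski, \emph{Linear extensions, linear averagings, and their
applications to linear topological classification of spaces of continuous functions},
Dissertationes Math. \textbf{58} (1968).

\bibitem{PS} G.~Plebanek and A.~Salguero-Alarc\'on, \emph{The complemented subspace
problem for $C(K)$-spaces: a counterexample}, Adv. Math. \textbf{426} (2023), 109103.

\bibitem{Ros72} H.~P. Rosenthal, \emph{On factors of $C([0,1])$ with non-separable dual},
Israel J. Math. \textbf{13} (1972), 361--378.

\bibitem{Ros03} H.~P. Rosenthal, \emph{The Banach spaces $C(K)$}, Handbook of the geometry
of Banach spaces, Vol.~2, North-Holland, Amsterdam, 2003, 1547--1602.

\bibitem{Zip} M.~Zippin, \emph{The finite-dimensional $P_\lambda$ spaces with
small~$\lambda$}, Israel J. Math. \textbf{39} (1981), 359--364; correction, ibid.
\textbf{48} (1984), 255--256.

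\end{thebibliography}

\end{document}
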